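\documentclass[11pt]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\FF}{\mathbb F}
\newcommand{\DD}{\mathbb D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Pic}{Pic}

\title{Weighted counts and equidistribution\\ of $\ell$-adic local systems on a curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

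\begin{document}
\maketitle

\begin{abstract}
Drinfeld and Yu showed that the Frobenius-fixed irreducible local systems of rank $n$ on a curve over a finite field are counted like the points of a variety. We extend this count to non-constant coefficients, built from the stalks and the cohomology of the local systems. The weighted count is given by a Lefschetz formula in Weil numbers, with rational multiplicities, and is divisible by the class number. Its dominant term is given by the invariants of a monodromy group, so Deligne's equidistribution theorem holds on the set of local systems. For instance, in genus at least $5$ the zeros of the adjoint $L$-functions are distributed like the eigenvalues of a random symplectic matrix.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Main results}

Fix a finite field $\FF_q$ of characteristic $p$ and, over it, a smooth projective geometrically connected curve $X_1$ of genus $g\ge2$. Write $X_k$ and $X$ for its base changes to $\FF_{q^k}$ and to an algebraic closure $\FF$. Write $F$ for the Frobenius endomorphism of $X$ and for the operators it induces. Choose a prime $\ell\ne p$ and identify $\Ql$ with $\mathbb C$. Let $E_n(k)$ be the set of isomorphism classes of irreducible rank $n$ local systems on $X$ fixed by $F^{k*}$, and put $D=(g-1)n^2+1$. Drinfeld \cite{Dr} for $n=2$, and Yu \cite{Yu} for all $n$, proved that
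\begin{equation}\label{yu}
|E_n(k)|=|\Pic^0(\FF_{q^k})|\sum_i m_i\alpha_i^k=q^{kD}+O(q^{k(D-1/2)}),
\end{equation}
with integers $m_i$ and Weil integers $\alpha_i$. In fact the count is a universal polynomial in the Weil numbers of the curve.

Deligne \cite{De} conjectured such formulas in the presence of ramification; cases are proved in \cite{DF,Yu2,Yu3}. Abe and Yu \cite{AY} recently obtained a fixed point formula for the count on a $p$-adic moduli space, for liftable varieties of any dimension. These results give every local system the weight $1$.

For a variety, counting points is the constant case of two more general theorems. Grothendieck's trace formula allows coefficients in a sheaf. Deligne's theorem \cite{WII} computes its dominant term from a monodromy group, and this gives equidistribution. Kontsevich \cite{Ko} proposed to view Hecke eigenvalues as coefficients on the set of local systems, and raised rationality questions for the resulting sums. In rank $1$, equidistribution is part of the theory of Katz \cite{Ka12} and Forey, Fres\'an and Kowalski \cite{FFK} for characters of commutative groups; see also \cite{Zu}. We know of no analogue for $n\ge2$. Our purpose is to prove both theorems in every rank.

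Let $n\ge 2$. A \emph{Weil number} is an algebraic number, integral away from $p$, all of whose conjugates have modulus $q^{w/2}$ for one $w\in\mathbb Z$. A \emph{coefficient} is a pair $a=(\rho,\cF)$. Here $\rho$ is a non-trivial irreducible representation of $PGL_n$, and $\cF$ is a perverse sheaf on $X_1$, pure of weight $0$, whose Frobenius eigenvalues are Weil numbers. For $V\in E_n(k)$, the operator $F^k$ acts canonically on
\[
T_a(V)=R\Gamma(X,\rho(V)\otimes\cF).
\]
We call $V$ \emph{good} for $a$ if $T_a(V)$ is concentrated in degree $0$. It is then pure of weight $0$ and of dimension $N_a=\dim\rho\cdot\chi(X,\cF)$. So $F^k$ defines a conjugacy class $\Theta_a(V,k)$ in $U(N_a)$. There are two main examples.
\begin{itemize}
\item If $\cF$ is the skyscraper at a rational point $x$, then $T_a(V)=\rho(V)_x$. Its traces are Hecke eigenvalues, and every $V$ is good.
\item If $\cF=\Ql[1](\frac12)$, then $\Theta_a(V,k)$ records the zeros of $L(X_k,\rho(V),t)$. For the adjoint representation $\rho=\ad$, every $V$ is good.
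\end{itemize}
A \emph{weight} is a function $w(V,k)$ that is a polynomial over $\mathbb Z$ in the Taylor coefficients of finitely many of the series $\det(1-tF^k\mid T_a(V))$.

\begin{thm}\label{main}
Let $g\ge2$ and $n\ge2$.
\begin{enumerate}
\item For every weight $w$ there are finitely many Weil numbers $\alpha_i$ and rational numbers $m_i$ such that
\[
\sum_{V\in E_n(k)}w(V,k)=|\Pic^0(\FF_{q^k})|\sum_i m_i\alpha_i^k\qquad\text{for all }k\ge1 .
\]
\item Let $A$ be a finite set of coefficients, $U_A=\prod_{a\in A}U(N_a)$ and $\Theta=(\Theta_a)_{a\in A}$. All but $O(q^{k(D-1/4)})$ elements of $E_n(k)$ are good for every $a\in A$. There are a closed subgroup $K\subset U_A$ and an element $\theta\in U_A$ normalising $K$ such that, for every representation $\tau$ of $U_A$,
\[
q^{-kD}\sum_{V\in E_n(k)\ \mathrm{good}}\tr\tau(\Theta(V,k))=\tr(\theta^k\mid\tau^K)+O(q^{-k/8}).
\]
If every $V$ is good, the error is $O(q^{-k/2})$.
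\end{enumerate}
\end{thm}

The main term in (2) is the average of $\tr\tau$ over $\theta^kK$. Thus the classes $\Theta(V,k)$ become equidistributed for the Haar measure on this coset. The next theorem shows that $K$ is as large as the philosophy of Katz and Sarnak \cite{KS} predicts. Write the highest weight of $\rho$ as $n$ integers with sum $0$, and let $h(\rho)$ be the sum of the positive ones. For example $h(\ad)=1$.

\begin{thm}\label{big}
Let $A$ consist of $(\rho,\Ql[1](\frac12))$, and put $N=(2g-2)\dim\rho$. Assume either that $g\ge4h(\rho)+1$, or that $\rho=\ad$, $g\ge3$ and $p\nmid n$. Then one can take $\theta=1$, with $K=USp(N)$ if $\rho$ is self-dual and $K=SU(N)$ otherwise.
\end{thm}

For example, if $g\ge5$, then every moment $\sum_V L(X_k,\ad V,q^{-k/2})^r$ is given by an exact formula in Weil numbers, and equals
\[
q^{kD}\int_{USp(N)}\det(1-u)^r\,du+O(q^{k(D-1/2)}).
\]

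\begin{rmk}
Two points remain open. We expect the $m_i$ to be integers, as they are for $w=1$, but we prove only that they are rational. We also do not determine $K$ when $g$ is small compared with $h(\rho)$.
\end{rmk}

\subsection{Approach}

Theorem \ref{main}(1) follows from the Arthur--Lafforgue trace formula, in the form computed by Yu, with a Hecke operator inserted. The geometric side is the trace of a sheaf, as in \cite{FN}. The spectral side is handled by an induction on the rank in which the points carrying the Hecke operators vary.

This does not give the dominant term, because the Eisenstein terms can be larger than the sum we want. We remove them at the level of sheaves. We apply Hecke functors to one pure perverse sheaf $\cP$ on the stack of bundles, and discard the summands that are killed by the eigensheaves of good local systems. The remaining summands are perverse and form a Tannakian category. The quotient by negligible objects, and the use of categorical dimension and hard Lefschetz, are modelled on the commutative case \cite{GL,KW,Ka12,FFK}. Exactness of Hecke functors on a related quotient is due to Gaitsgory \cite{Ga04}.

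In place of Fourier inversion we use \eqref{yu}. Its dominant term shows that the trace function of $\cP$ is almost entirely cuspidal. The Cauchy--Schwarz inequality then disposes of the rest of the spectrum.

\section{Passage to the automorphic side}

Throughout, $Q=q^k$, and implied constants do not depend on $k$ or $V$. We call $V$ \emph{periodic} if it lies in some $E_n(k)$. Every $V\in E_n(k)$ descends to $X_k$ with determinant of finite order. By \cite{La02} it is then pure of weight $0$, its Frobenius eigenvalues are Weil numbers, and it corresponds to an unramified cusp form $f_V$.

\subsection{Whittaker coefficients}

Let $\Omega$ be the canonical bundle and $\cE_0=\Omega^{n-1}\oplus\dots\oplus\Omega\oplus\mathcal O$. Let $\Bun$ be the stack of bundles with the rank and degree of $\cE_0$. Scalar products are taken on $\Bun(\FF_Q)$, each bundle having mass $1/|\Aut|$. The $f_V$ are pairwise orthogonal there, since their representations are not inertially equivalent.

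Call a bundle \emph{very unstable} if two consecutive Harder--Narasimhan slopes differ by more than $2g-2$. Cusp forms vanish on such bundles. Fix a quasi-compact open $\mathcal U=[Y/GL_r]$ of $\Bun$, defined over $\FF_q$, that contains all the other bundles.

Let $\mathcal N$ classify bundles with a full flag and isomorphisms $\mathrm{gr}_i\cong\Omega^{n-i}$. Such a flag is the Harder--Narasimhan flag. Let $\psi$ be a non-trivial additive character applied to the sum of its $n-1$ extension classes in $H^1(\Omega)$. If $|\Aut\cE_0|=(Q-1)^nQ^u$, then $\mathcal N(\FF_Q)$ has mass $\mu=Q^{n-1-u}$. Normalise $f_V$ so that $f_V\overline\psi$ has average $1$ on $\mathcal N(\FF_Q)$.

\begin{lem}\label{norm}
We have $f_V(\cE_0)=(Q-1)^{n-1}$ and $\|f_V\|^2=\mu Q^{D-1}(1+O(Q^{-1/2}))$.
\end{lem}

\begin{proof}
Given $s:\Omega^{n-1}\hookrightarrow\cE$, the Fourier expansion \cite{FGKV} writes $f_V(\cE)$ as a sum of values of the Whittaker function. The sum runs over flags beginning with $s$, with identifications $\mathrm{gr}_i\cong\Omega^{n-i}(D_i)$ where $0\le D_1\le\dots\le D_n$. For $\cE_0$ all $D_i$ vanish. The flag is then unique and split, and there are $(Q-1)^{n-1}$ identifications.

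Write $L(X_k,V\otimes V^\vee,t)=\sum c_dt^d$. Rankin--Selberg unfolding (see \cite{Ly}) gives
\[
\sum_{\deg\cE=\deg\cE_0+d}\bigl(Q^{h^0(\cE\otimes\Omega^{1-n})}-1\bigr)\frac{|f_V(\cE)|^2}{|\Aut\cE|}=\mu c_d .
\]
For $d$ a large multiple of $n$, the left side is $(Q^{d-D+1}-1)\|f_V\|^2$. Moreover $Q^{-d}c_d$ tends to
\[
(1-Q^{-1})^{-1}\det(1-Q^{-1}F^k\mid H^1(X,V\otimes V^\vee)),
\]
which is $1+O(Q^{-1/2})$ by purity.
\end{proof}

Let $\Psi$ be the direct image of $\psi$ on $\Bun(\FF_Q)$, scaled to have norm $1$. Attach independent Haar-distributed elements $g_x\in PU(n)$ to the points $x\in X_1(\FF_Q)$. A polynomial $\varphi$ in their characters defines a Hecke operator $\mathsf T_\varphi$. It acts on $f_V$ by the value $\varphi(V)$ of $\varphi$ at the Frobenius classes of $V$.

\begin{lem}\label{poinc}
For every $\varphi$,
\begin{equation}\label{sieve}
Q^{-D}\sum_{V\in E_n(k)}|\varphi(V)|^2\le(1+O(Q^{-1/2}))\,\langle \mathsf T_{|\varphi|^2}\Psi,\Psi\rangle .
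\end{equation}
Now let $\varphi=\prod_i\tr\rho_i(g_{x_i})$, with the $x_i$ not necessarily distinct, and put $B=\sum h(\rho_i)x_i$.
\begin{enumerate}
\item[(a)] If $H^0(X,\Omega^{-1}(B))=0$, then $\langle\mathsf T_\varphi\Psi,\Psi\rangle=\int\varphi$.
\item[(b)] In all cases $\langle\mathsf T_\varphi\Psi,\Psi\rangle=Q^{-D}\sum_V\varphi(V)+O(Q^{-1/2})$, uniformly in the $x_i$.
\end{enumerate}
\end{lem}

\begin{proof}
Before scaling, $\Psi$ has squared norm $(Q-1)\mu$ and scalar product $\mu$ with $f_V$. So Lemma \ref{norm} gives $|\langle\Psi,f_V\rangle|^2/\|f_V\|^2=Q^{-D}(1+O(Q^{-1/2}))$, and \eqref{sieve} is Bessel's inequality.

(a) Expand $\varphi$ in irreducible characters of $\prod_xPU(n)$, and let $\varphi'$ be a non-trivial one that occurs. By the Casselman--Shalika formula, $\mathsf T_{\varphi'}\Psi$ is supported on bundles with a flag whose $i$-th step has determinant $\Lambda_i(-B_i)$. Here $\Lambda_i=\Omega^{n-1}\otimes\dots\otimes\Omega^{n-i}$, we have $0\le B_i\le B$, and some $B_i$ is non-zero.

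Suppose such a bundle $\cE$ is also in the support of $\Psi$. Then $\bigwedge^i\cE$ has the subbundle $\Lambda_i$, and the quotient is filtered by line bundles $\Lambda_i\otimes\Omega^{-j}$ with $j\ge1$. If $B_i\ne0$, the subbundle $\Lambda_i(-B_i)$ is not contained in $\Lambda_i$. So $\Omega^{-j}(B_i)$ has a section for some $j\ge 1$, against the hypothesis. The two supports are therefore disjoint.

(b) By \eqref{yu}, the part of $\Psi$ orthogonal to all $f_V$ has squared norm $O(Q^{-1/2})$. Only the generic automorphic spectrum contributes to $\Psi$. It is induced from unitary cuspidal representations \cite{MW}, hence tempered \cite{La02}. On it $\mathsf T_\varphi$ has norm at most $\prod\dim\rho_i$.
\end{proof}

\subsection{Eigensheaves}\label{eigen}

Complexes on $\Bun$ are assumed bounded and constructible on each quasi-compact open. Geometric Satake \cite{MV} attaches to a representation $W$ of $PGL_n^I$ a functor $H_W$ from complexes on $\Bun$ to complexes on $\Bun\times X^I$. We use the following theorem of Frenkel, Gaitsgory and Vilonen \cite{FGV}; see also \cite{Ga04,Ga07}. For periodic $V$ there is a perverse sheaf $\mathcal A_V$ with these properties.
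\begin{enumerate}
\item[(i)] It is a Hecke eigensheaf for $V^\vee$: there are isomorphisms $H_W\mathcal A_V\cong\mathcal A_V\boxtimes W(V^\vee)$, compatible with composition, permutation and restriction to diagonals.
\item[(ii)] It is cuspidal, so its stalks at very unstable bundles vanish.
\item[(iii)] Its pullback to the stack of pairs $(\cE,s)$ is, up to shift, the $!$-direct image of the Whittaker sheaf. This is the sheaf form of the Fourier expansion.
\item[(iv)] If $V\in E_n(k)$, all this is defined over $\FF_Q$, and the trace function of $\mathcal A_V$ is a non-zero multiple of $\overline{f_V}$.
\end{enumerate}
Put $\Phi_V(\cK)=R\Gamma_c(\Bun,\cK\otimes\mathcal A_V)$. By (ii) this depends only on $\cK|_{\mathcal U}$. It is bounded above, with finite-dimensional cohomology groups. If $\cK$ is mixed over $\FF_Q$ with trace function $t_\cK$, the trace of $F^k$ on $\Phi_V(\cK)$ is a fixed non-zero multiple of $\langle t_\cK,f_V\rangle$ \cite{Su2}.

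Let $\cP$ be the intersection complex of the closure of the point $\cE_0\in\Bun$, normalised to weight $0$.

\begin{lem}\label{line}
The highest non-zero cohomology group $H^{d_V}\Phi_V(\cP)$ is a line. For $V\in E_n(k)$,
\[
|\langle t_\cP,f_V\rangle|^2/\|f_V\|^2=Q^{-D}(1+O(Q^{-1/2})).
\]
\end{lem}

\begin{proof}
A specialisation of $\cE_0$ with the same Harder--Narasimhan polygon has the same graded pieces. It therefore specialises back to $\cE_0$, so it equals $\cE_0$. A polygon whose slope gaps are all at most $2g-2$ lies below that of $\cE_0$. Hence every other point of the support of $\cP$ is very unstable, and $\cP\otimes\mathcal A_V$ is supported at $\cE_0$.

By (iii) and the proof of Lemma \ref{norm}, the stalk of $\mathcal A_V$ at $\cE_0$ is a shift of $R\Gamma_c(\mathbb G_m^{n-1},\Ql)$. As $\Aut\cE_0$ is connected, the first claim follows. For the second, $|t_\cP(\cE_0)|^2=Q^{n+u}$ gives $|\langle t_\cP,f_V\rangle|^2=Q^{n-u}(Q-1)^{-2}$. Now apply Lemma \ref{norm}.
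\end{proof}

\section{The trace formula with coefficients}

In this section we prove Theorem \ref{main}(1).

\subsection{Geometric functions}

For a permutation $\sigma$ of a finite set $I$, put
\[
X^\sigma(k)=\{x\in X(\FF)^I: F^kx_i=x_{\sigma i}\}.
\]
For each orbit $o$ of $\sigma$, such an $x$ gives a point $x_o\in X_1(\FF_{Q^{|o|}})$, up to conjugation over $\FF_Q$.

A \emph{basic} function of $(k,x)$ has the form $\tr(\sigma^{-1}F^k\mid\cK_x)$. Here $\cK$ is a constructible sheaf on $X_1^I$ whose eigenvalues are Weil numbers, with a lift of $\sigma$ of finite order. A function is \emph{geometric} if its product with finitely many factors $Q^j-1$ is a $\overline{\mathbb Q}$-linear combination of basic functions.

Geometric functions form a ring containing $Q^{\pm1/2}$. By Grothendieck's trace formula and \cite{WII}, they are stable under summation over the variables in one orbit. If $t$ is geometric for $\sigma^d$, then $(k,x)\mapsto t(dk,x)$ is geometric for $\sigma$: replace $\cK$ by $\bigotimes_{b<d}\sigma^{b*}\cK$.

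\begin{prop}\label{geo}
Let $m\ge1$. Let $\varphi$ be a regular class function on $\prod_oGL_m$, defined over $\overline{\mathbb Q}$ and invariant under $(g_o)\mapsto(z^{|o|}g_o)$. Then
\[
(k,x)\longmapsto\sum_{V\in E_m(k)}\varphi\bigl((\mathrm{Fr}_{x_o}\mid V)_o\bigr)
\]
is geometric.
\end{prop}

The invariance makes each term independent of the descent of $V$ to $X_k$. We argue by induction on $m$, and may assume $\varphi=\prod_o\tr\rho_o$. Let $h=h_{k,x}$ be the spherical Hecke function with eigenvalue $\varphi((\mathrm{Fr}_{x_o})_o)$. Let $J^T(h)$ be its truncated trace on the component of degree $-1$, defined as in \cite[\S3.2]{Yu}.

\subsection{The geometric part}

When all simple roots are large on $T$, we have by \cite[p.~227, Proposition 11]{La97}
\begin{equation}\label{JT}
J^T(h)=\sum_{\cE\ T\text{-semistable}}\frac1{|\Aut\cE|}\sum_\gamma h(\cE,\gamma),
\end{equation}
where $\gamma$ runs over the automorphisms of the generic fibre of $\cE$. The threshold does not depend on $(k,x)$. Indeed, the proof needs only that a Harder--Narasimhan gap of this size splits the bundle and is respected by every $\gamma$ in the support of $h$. Those $\gamma$ have poles of total degree bounded in terms of $\varphi$.

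The function $h$ is the trace of $\sigma^{-1}F^k$ on the Satake sheaf of $\boxtimes_{i\in I}\rho_{o(i)}$. Write the stack of $T$-semistable bundles as $[Y'/GL_s]$. Pull the Satake sheaf back to the scheme of triples $(y,x,\gamma)$ with $y\in Y'$, and take its $!$-direct image on $X_1^I$. Its trace is $|GL_s(\FF_Q)|$ times \eqref{JT}. So \eqref{JT} is geometric.

Arthur's decomposition of the truncation functions writes $J^T(h)$ as a linear combination of finitely many lattice-point counting functions of $T$. These depend only on $m$, and are quasi-polynomial on the closed positive chamber (\cite[4.5.5, 5.2.1]{Ch}, \cite[\S3.3]{Yu}). A quasi-polynomial that vanishes for all large $T$ vanishes at $0$. Hence $J^0(h)=\sum_jc_jJ^{T_j}(h)$, with rational $c_j$ and large $T_j$ independent of $(k,x)$. Thus $J^0(h)$ is geometric.

\subsection{The spectral part}

We use the notation of \cite[\S\S4--6]{Yu}. Lafforgue's spectral expansion \cite[p.~307, Th\'eor\`eme 11]{La97} holds for any test function; we take it in the corrected form of \cite[\S5.2]{Yu}. Each unramified induced space is a line, on which $h$ acts by a scalar $\hat h(\pi\otimes\lambda)$. This scalar is regular in $\lambda$ and common to all members of the $(G,L)$-family. It therefore factors out of the limits computed in \cite[\S5.3]{Yu}. Together with \cite[Th\'eor\`eme 4.2.4]{Yu}, that computation gives
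\begin{equation}\label{spec}
J^0(h)=\sum_{(P,\pi)}\ \sum_{w,\lambda_w}c\int_{\mathrm{Im}\,X_L^G}\hat h(\pi\otimes\lambda\lambda_w)\sum_{\mathcal B}\prod_{\beta\in\mathcal B}n_\beta^\flat\bigl((\lambda\lambda_w)^{\beta^\vee}\bigr)\,d\lambda .
\end{equation}
Here $(P,\pi)$ runs over the inertial classes of discrete pairs and $L=L^w$. The sets $\mathcal B$ consist of roots whose restrictions form a basis of $\mathfrak a_L^{G,*}$ inside $-\Phi_{Q_L}$. Finally $n_\beta^\flat=zn_\beta'/n_\beta$, where $n_\beta(z)$ is the scalar intertwining factor.

Each factor of $\pi$ has the form $\pi_i\boxtimes\nu$, where we choose $\pi_1,\dots,\pi_s$ cuspidal and inertially distinct. By \cite[Proposition 2.1.3]{Yu}, $\pi_i$ corresponds to a sheaf $\mathcal V_i$ induced from some $V_i\in E_{m_i}(kd_i)$. The \emph{type} of $(P,\pi)$ consists of the $m_i$, the $d_i$ and the multiplicities of the $\pi_i\boxtimes\nu$. There are finitely many types. The type determines the finite set of pairs $(w,\lambda_w)$. It also determines the algebraic constants $c$, because the factor $n_\pi(w,\cdot)$ in $c$ is a root of unity computed in \cite[\S6.2]{Yu}.

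One type has $m_1=m$. It contributes the sum in Proposition \ref{geo}, with coefficient $1$. For $m=1$ there is no other type. It remains to show that any other type contributes a geometric function.

By \cite[\S6.1]{Yu}, $n_\beta$ has no zero or pole on $|z|=1$. It is a constant times a product of factors $L(\mathcal V_i\otimes\mathcal V_{i'}^\vee,Q^bz)^{\pm1}$, with $b\in\frac12\mathbb Z$ fixed by the type. The poles of these $L$-functions are fixed by the type, and their zeros have modulus $Q^{-1/2}$. The Fourier coefficients of $n^\flat_\beta$ are power sums of the zeros and poles of $n_\beta$. Each is therefore a linear combination of $1$ and of sums
\[
\sum_{y\in X_1(\FF_{Q^j})}\tr(\mathrm{Fr}_y\mid\mathcal V_i)\,\tr(\mathrm{Fr}_y\mid\mathcal V_{i'}^\vee),
\]
with coefficients in $\overline{\mathbb Q}[Q^{\pm1/2}]$ depending only on the type.

Now $\hat h$ is a Laurent polynomial of bounded degree in $\lambda$, and $\mathcal B$ restricts to a basis. So only a fixed finite set of Fourier coefficients matters. The integral in \eqref{spec} is thus a fixed finite combination of sums, over auxiliary points $y$, of polynomials in the Frobenius classes of the $V_i$ at the conjugates of $x$ and $y$. The integrand is invariant under a common twist of all the $\pi_i$, and integrating over $\lambda$ averages over the relative twists. So these polynomials may be taken invariant under a constant twist of each $V_i$ separately.

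Up to a constant factor, the sum over the pairs of our type is the sum over the tuples $(V_i)\in\prod E_{m_i}(kd_i)$ for which the $F^{kb*}V_i$, $0\le b<d_i$, are all distinct. Remove this condition by inclusion--exclusion. Imposing equalities $F^{kb*}V_i=V_{i'}$ leaves an unrestricted sum over fewer local systems, or over smaller fields. The summand keeps its form, since the Frobenius class of $F^{k*}V$ at $y$ is that of $V$ at $F^ky$.

For fixed $y$, each unrestricted sum is a linear combination of products of sums as in Proposition \ref{geo}, in ranks $m_i<m$ and over extensions of $\FF_Q$. These are geometric by induction, and stay so after summing over $y$. This proves Proposition \ref{geo}.\qed

\subsection{Proof of Theorem \ref{main}(1)}\label{twist}

By Newton's identities, a weight is a polynomial over $\mathbb Q$ in the sums
\[
\tr(F^{kj}\mid T_a(V))=\sum_{y\in X_1(\FF_{Q^j})}\tr(\mathrm{Fr}_y\mid\rho(V))\,t_\cF(y).
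\]
So $S_k=\sum_Vw(V,k)$ is a geometric function of $k$, by Proposition \ref{geo}.

Write $w(V,k)=\tr(F^k\mid\mathbb T(V))$, where $\mathbb T(V)$ is a virtual space, functorial in the projectivisation of $V$. The group $\mathcal J$ of finite order characters of $\pi_1(X)$ acts on local systems by twisting. By Lang's theorem, $F^k-1$ is surjective on $\mathcal J$, with kernel of order $|\Pic^0(\FF_Q)|$. Hence every fixed twist class contains a fixed $V$.

The stabiliser $Z_V\subset\mathcal J$ of $V$ is the finite automorphism group of its projectivisation. A twist $V\otimes\chi$ is fixed if and only if $z=F^{k*}\chi/\chi$ lies in $Z_V$, and then its Frobenius structure differs from that of $V$ by $z$. Averaging over $z$ gives
\begin{equation}\label{classes}
u_k:=\frac{S_k}{|\Pic^0(\FF_Q)|}=\sum_{\text{fixed twist classes}}\tr\bigl(F^k\mid\mathbb T(V)^{Z_V}\bigr).
\end{equation}
In particular $u_k$ is integral away from $p$.

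As $S_k$ is geometric, $u_k$ is a quotient of two $\overline{\mathbb Q}$-linear combinations of $k$-th powers of Weil numbers. So all $u_k$ lie in one finitely generated ring. The Hadamard quotient theorem \cite{vdP} says that such a quotient is an exponential polynomial $\sum m_i(k)\alpha_i^k$. The denominator is $\pm1$ plus terms $c\beta^k$ with $|\beta|>1$. Comparing terms in order of increasing modulus shows that the $m_i$ are algebraic constants and the $\alpha_i$ are Weil numbers.

Finally, \eqref{classes} gives $u_{kr}\equiv u_k^r \pmod r$ for primes $r\ne p$, since the classes fixed by $F^{kr}$ but not by $F^k$ come in orbits of size $r$. Thus $\sum_i(m_i^r-m_i)\alpha_i^{kr}\equiv0$ for all $k$. By Vandermonde, $m_i^r\equiv m_i\pmod r$ for almost all $r$. By Chebotarev, $m_i\in\mathbb Q$.\qed

\section{The monodromy group}

In this section $A$ is a finite set of coefficients, each defined over some finite extension of $\FF_q$. ``Good'' means periodic and good for all $a\in A$. We assume that a good $V$ exists.

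\subsection{Negligible summands}

For $a=(\rho,\cF)$ put $a^\vee=(\rho^\vee,\DD\cF)$ and $H_a\cK=\mathrm{pr}_*(H_\rho\cK\otimes\cF)$, where $\mathrm{pr}:\Bun\times X\to\Bun$. The projection formula on the Hecke stack and property (i) of \S\ref{eigen} give isomorphisms, natural in $\cK$,
\begin{equation}\label{Phi}
\Phi_V(H_a\cK)\cong T_a(V)\otimes\Phi_V(\cK).
\end{equation}
There are also natural transformations
\begin{equation}\label{str}
H_aH_b\cong H_bH_a,\qquad \mathrm{id}\to H_{a^\vee}H_a\to\mathrm{id}.
\end{equation}
The first exchanges the factors of $X^2$. The others come from $\Delta_*\Ql\to\DD\cF\boxtimes\cF\to\Delta_*\DD\Ql$ on $X^2$, from $1\to\rho^\vee\otimes\rho\to1$ over the diagonal, and from the unit and trace of $X$. By (i), they correspond under \eqref{Phi} to the flip, the coevaluation and the evaluation.

A \emph{word} $\ba$ is a finite sequence of elements of $A$ and of their duals. Let $H_\ba$ be the composite of the corresponding functors, and $T_\ba(V)$ the tensor product of the corresponding spaces.

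\begin{lem}\label{dec}
Over $\FF$, the complex $H_\ba\cP$ is a locally finite direct sum of shifted simple perverse sheaves. If $S[j]$ occurs, so does $S[-j]$.
\end{lem}

\begin{proof}
It is the direct image of a pure perverse sheaf under a projective map from an iterated Hecke stack. On each quasi-compact open, apply the decomposition theorem and relative hard Lefschetz \cite{BBD,Su1}. The splittings over an increasing sequence of such opens form an inverse system of non-empty finite-dimensional affine spaces, so they can be chosen compatibly.
\end{proof}

\begin{lem}\label{neg}
Let $S[j]$ be a summand of $H_\ba\cP$, with $S$ simple. Either $\Phi_V(S)=0$ for all good $V$, or $j=0$ and $H^{d_V}\Phi_V(S)\ne0$ for all good $V$.
\end{lem}

\begin{proof}
Let $e$ be the projector onto $S[j]$. Using \eqref{str}, form the composite
\[
\cP\to H_{\ba^\vee}H_\ba\cP\xrightarrow{H_{\ba^\vee}(e)}H_{\ba^\vee}H_\ba\cP\to\cP .
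\]
Since $\cP$ is simple, it is a scalar $c$, which does not involve $V$.

For good $V$, the space $T_\ba(V)$ lies in degree $0$, and $\Phi_V(e)$ is a projector on $T_\ba(V)\otimes H^i\Phi_V(\cP)$. Its partial trace over $T_\ba(V)$ is $c$. Taking the full trace gives
\[
\dim H^i\Phi_V(S[j])=c\cdot\dim H^i\Phi_V(\cP)\qquad\text{for all $i$ and all good $V$.}
\]
If $c=0$ we are in the first case. Otherwise $\Phi_V(S[j])$ has top degree $d_V$. The same argument applies to the summand $S[-j]$. As $\Phi_V(S)\neq0$, the complex $\Phi_V(S[-j])$ also has top degree $d_V$. Hence $j=0$.
\end{proof}

Call the summands of the first kind \emph{negligible}. The others meet $\mathcal U$, so they are finite in number. Let $L_\ba\subset{}^pH^0(H_\ba\cP)$ be their sum, and put $I_\ba=\Hom(\cP,L_\ba)$.

\subsection{The group}

\begin{prop}\label{group}
Fix a good $V$. There is a reductive subgroup $G\subset\prod_{a\in A}GL(T_a(V))$ such that $H^{d_V}\Phi_V$ identifies $\Hom(L_\ba,L_\bb)$ with $\Hom_G(T_\ba(V),T_\bb(V))$. In particular $I_\ba=T_\ba(V)^G$. Moreover:
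\begin{enumerate}
\item[(a)] If $A$ is defined over $\FF_Q$ and $V\in E_n(k)$, then $F^k$ acting on the $T_a(V)$ normalises $G$.
\item[(b)] If $A$ is defined over $\FF_q$, some $\theta\in\prod GL(T_a(V))$ normalises $G$ and acts as $F$ on every $I_\ba$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\omega=H^{d_V}\Phi_V$. By Lemma \ref{line} and \eqref{Phi}, we may identify $\omega(H_\ba\cP)$ with $T_\ba(V)$. Let $\mathcal C(\ba,\bb)$ be the image of $\Hom(H_\ba\cP,H_\bb\cP)$ in $\Hom(T_\ba(V),T_\bb(V))$. By Lemma \ref{neg}, $\omega$ kills the negligible summands and no simple summand of $L_\ba$. Hence $\mathcal C(\ba,\bb)\cong\Hom(L_\ba,L_\bb)$.

These spaces are stable under composition. They are stable under $u\mapsto\mathrm{id}\otimes u$, by applying $H_a$. They contain the flips, evaluations and coevaluations by \eqref{str}. So they are stable under tensor products. After adding direct sums and summands, $\mathcal C$ is a semisimple rigid symmetric tensor category with a fibre functor and $\End(1)=\Ql$. It is therefore the category of representations of a reductive group $G$ \cite{DM}.

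In (a), $\omega$ commutes with $F^k$, so $F^k$ preserves the $G$-invariant tensors. These determine $G$.

In (b), $F$ permutes the good local systems, so it preserves negligibility. It commutes with the $H_a$ and with \eqref{str}. Thus it defines a tensor automorphism of $\mathcal C$ fixing the words. Over an algebraically closed field the fibre functors $\omega$ and $\omega\circ F$ are isomorphic, and an isomorphism gives $\theta$.
\end{proof}

\subsection{Averages}

A \emph{Weil structure of level $k$} on a word $((\rho_i,\cF_i))_i$ is a permutation $\sigma$ with $\rho_{\sigma i}=\rho_i$, together with isomorphisms $F^{k*}\cF_{\sigma i}\cong\cF_i$ that are pure of weight $0$. It makes $H_\ba\cP$ a pure complex over $\FF_Q$. It also gives operators $\phi$ on $I_\ba$, and on $T_\ba(V)$ for good $V\in E_n(k)$. All their eigenvalues have modulus $1$.

Let $b(\ba)$ be the total dimension of $H^*_c(Y,\cK\otimes\DD\cK)$, where $\cK$ is the pullback of $\cP\oplus H_\ba\cP$ to $Y$.

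\begin{prop}\label{avg}
Let $\varepsilon\ge Q^{-1/2}$, and suppose that at most $\varepsilon Q^D$ elements of $E_n(k)$ are not good. Then
\[
Q^{-D}\sum_{V\in E_n(k)\ \mathrm{good}}\tr(\phi\mid T_\ba(V))=\tr(\phi\mid I_\ba)+O(\varepsilon^{1/2}).
\]
The constant depends on $\ba$ only through bounds for $b(\ba)$ and $\dim T_\ba(V)$.
\end{prop}

\begin{proof}
Let $L,L'$ be perverse and pure of weight $0$ on $Y$. Then $\overline{t_{L'}}=t_{\DD L'}$. The group $H^i_c(Y,L\otimes\DD L')$ has weights $\le i$, vanishes for $i>0$, and is dual to $\Hom(L,L')$ for $i=0$. This gives the orthogonality relation of \cite[Chapter 1]{Ka05}:
\[
\langle t_L,t_{L'}\rangle=\tr(\phi\mid\Hom(L',L))+O(Q^{-1/2}),
\]
with constant bounded by the Betti numbers. It holds on $\mathcal U=[Y/GL_r]$ as well, since $GL_r$ is connected and has $Q^{r^2}(1+O(Q^{-1}))$ points.

Apply it to $v=t_{L_\ba}$ and $v_0=t_\cP$ on $\mathcal U(\FF_Q)$. As $L_\ba$ is a summand of $H_\ba\cP$, the Betti numbers are at most $b(\ba)$. We get
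\[
\|v\|=O(1),\qquad\|v_0\|^2=1+O(Q^{-1/2}),\qquad\langle v,v_0\rangle=\tr(\phi\mid I_\ba)+O(Q^{-1/2}).
\]
Let $v_1$ be the projection of $v_0$ onto the span of the $f_V$ with $V$ good. By Lemma \ref{line} and \eqref{yu}, $\|v_1\|^2=1+O(\varepsilon)$. So $\|v_0-v_1\|=O(\varepsilon^{1/2})$, and
\[
\langle v,v_1\rangle=\tr(\phi\mid I_\ba)+O(\varepsilon^{1/2}).
\]
For good $V$, the negligible constituents contribute nothing to $\Phi_V$. So \eqref{Phi} gives $\langle v,f_V\rangle=\tr(\phi\mid T_\ba(V))\langle v_0,f_V\rangle$, whence
\[
\langle v,v_1\rangle=\sum_{V\ \mathrm{good}}\tr(\phi\mid T_\ba(V))\,\frac{|\langle v_0,f_V\rangle|^2}{\|f_V\|^2}.
\]
Lemma \ref{line} finishes the proof.
\end{proof}

Suppose that $\varepsilon\to0$ as $k\to\infty$, and let $T$ be a direct sum of spaces $T_\ba$. Apply the proposition to $T\otimes T^\vee$. Powers of finitely many numbers of modulus $1$ return arbitrarily close to $1$, so
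\begin{equation}\label{end}
\dim\End_G(T)=\limsup_k\ Q^{-D}\sum_{V\ \mathrm{good}}|\tr(F^k\mid T(V))|^2 .
\end{equation}
Here $k$ runs over the integers for which $A$ is defined over $\FF_{q^k}$.

\section{Proof of Theorem \ref{main}(2)}

\subsection{The monodromy of stalks}

Consider skyscraper coefficients at distinct points $x_1,\dots,x_m\in X(\FF)$, including $\ad$ at each point. Every periodic $V$ is good. By geometric Satake, $\mathcal C$ contains all tensors invariant under $PGL_n^m$. So the group is a subgroup $G_{x_1,\dots,x_m}\subset PGL_n^m$. It does not depend on which other representations are included, and it maps onto the group of any subset of the points.

\begin{prop}\label{local}
There is a finite set $\Sigma\subset X(\FF)$ such that $G_{x_1,\dots,x_m}=PGL_n^m$ whenever the $x_i$ lie outside $\Sigma$ and no two of them add up to a canonical divisor.
\end{prop}

\begin{proof}
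Discard the finitely many $x$ with $2x$ canonical. For the others, \eqref{end} and Lemma \ref{poinc} show that $G_x$ is irreducible on $\ad$. Its Lie algebra is a subrepresentation, so $G_x$ is $PGL_n$ or finite.

Let $\Gamma\subset PGL_n$ be finite and irreducible on $\ad$. Normal abelian subgroups of its preimage in $SL_n$ are scalar, since they span stable commutative subalgebras of $M_n$. By Jordan's theorem, $|\Gamma|\le c(n)$. The normaliser of $\Gamma$ is also finite and irreducible on $\ad$, so it obeys the same bound.

There are finitely many such $\Gamma$ up to conjugacy. Hence there is a finite list of non-trivial irreducible $\rho$ such that $G_x$ is finite if and only if $\rho^{G_x}\ne0$ for one of them. Now $\rho^{G_x}=\Hom(\cP,{}^pH^0(H_\rho\cP|_{\mathcal U\times x}))$. By generic base change, its dimension is constant on a dense open subset of $X$. So the set of $x$ with $G_x$ finite is finite or cofinite.

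Suppose it is cofinite. By Proposition \ref{group}(a), almost all Frobenius elements of any periodic $V$ have order dividing $c(n)!$ in $PGL_n$. By the theorems of Chebotarev and Burnside, the projective monodromy of $V$ is finite of bounded order. Since $\pi_1(X)$ is topologically finitely generated, there are finitely many periodic twist classes. Then \eqref{classes} gives $|E_n(k)|=O(Q^g)$. This contradicts \eqref{yu}, because $D>g$. So $G_x=PGL_n$ outside a finite set $\Sigma$.

Let $x\ne y$ lie outside $\Sigma$, with $x+y$ not canonical. By \eqref{end} and Lemma \ref{poinc}, the commutant of $G_{x,y}$ on $\ad_x\oplus\ad_y$ has dimension at most $2$. So $G_{x,y}$ is not the graph of an automorphism, and by Goursat's lemma it is $PGL_n^2$. A closed subgroup of $PGL_n^m$ that maps onto every pair of factors is the whole group.
\end{proof}

\begin{cor}\label{unif}
Fix non-trivial irreducible $\rho_1,\dots,\rho_m$. Let $x_1,\dots,x_m$ lie outside $\Sigma$, with no two adding up to a canonical divisor. The following hold uniformly in the $x_i$.
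\begin{enumerate}
\item[(a)] If the $x_i$ lie in $X_1(\FF_Q)$ and $\varphi=\prod\tr\rho_i(g_{x_i})$, then $Q^{-D}\sum_V\varphi(V)=\int\varphi+O(Q^{-1/4})$.
\item[(b)] If the $x_i$ are distinct and $F^k$ permutes the pairs $(\rho_i,x_i)$, then
\[
Q^{-D}\sum_V\tr\Bigl(F^k\Bigm|\bigotimes_i\rho_i(V)_{x_i}\Bigr)=O(Q^{-1/4}).
\]
\end{enumerate}
\end{cor}

\begin{proof}
Apply Propositions \ref{avg} and \ref{local} with $\varepsilon=Q^{-1/2}$. In (a), Frobenius acts through the local copies of $PGL_n$, hence trivially on $I_\ba$. In (b), $I_\ba=0$. The complexes $H_\ba\cP$ are self-dual and are the fibres of one complex on $\Bun\times X^m$. So $b(\ba)$ is the total rank of a stalk of a constructible complex on $X^m$, and is bounded.
\end{proof}

\subsection{Most local systems are good}

Let $a=(\rho,\cF)$ and $p_j(V)=\tr(F^{kj}\mid T_a(V))$. If $V$ is not good, then $H^1(T_a(V))\ne0$ by hard Lefschetz. This space is pure of weight $1$, of dimension at most some $j_0$ independent of $V$. The other cohomology groups have lower weights and bounded dimensions.

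By Newton's identities, the first $j_0$ power sums of at most $j_0$ numbers of modulus $1$ cannot all be small. So there is $c>0$ such that, for large $k$ and every $V$ that is not good,
\begin{equation}\label{bad}
\sum_{j\le j_0}Q^{-j}|p_j(V)|^2\ge c .
\end{equation}

Expand $|p_j(V)|^2$ as a sum over $x,y\in X_1(\FF_{Q^j})$. We have $t_\cF(x)=O(Q^{-j/2})$ outside a finite set, and $t_\cF(x)=O(1)$ on it. Keep the pairs whose $2j$ conjugates are distinct, avoid this set, and satisfy the hypothesis of Corollary \ref{unif}. The other pairs contribute $O(Q^{j-1/2})$ for each $V$. Corollary \ref{unif}(b) now gives
\[
Q^{-D}\sum_VQ^{-j}|p_j(V)|^2=O(Q^{-1/4}).
\]
By \eqref{bad}, only $O(Q^{D-1/4})$ local systems are not good.

\subsection{End of the proof}

Good local systems therefore exist for any $A$. Take $G$ and $\theta$ from Proposition \ref{group}, and replace $\theta$ by its semisimple part. Let $G'$ be the Zariski closure of $G\theta^{\mathbb Z}$. It is reductive, and $G'/G$ is diagonalisable.

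Every character of $G'/G$ occurs in some $I_\ba$, so it has modulus $1$ at $\theta$. After changing $\theta$ by an element of $G$, we may thus assume that it lies in a maximal compact subgroup $K'$ of $G'$. Conjugate $K'$ into $U_A$, and put $K=K'\cap G$. This group is Zariski dense in $G$.

Apply Proposition \ref{avg} with $\varepsilon=O(Q^{-1/4})$ and $\phi=\sigma F^k$, where $\sigma$ permutes equal letters of $\ba$. This gives the required formula for the class function $u\mapsto\tr(\sigma u\mid T_\ba)$, the main term being its average over $\theta^kK$. These functions are the products of traces of powers of the components of $u^{\pm1}$. They span the characters of $U_A$.

If every $V$ is good, then $\tr\tau(\Theta(V,k))$ is a weight. By part (1), the error term is a finite sum $\sum c_i\beta_i^k$ with $|\beta_i|\in q^{\mathbb Z/2}$. As it tends to $0$, it is $O(q^{-k/2})$.\qed

\section{Proof of Theorem \ref{big}}

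Let $T=H^1(X,\rho(V))(\frac12)$ and $h=h(\rho)$. Under either hypothesis, $g\ge3$ and $N\ge12$.

A self-dual irreducible representation of an adjoint group is orthogonal. So if $\rho$ is self-dual, the cup product on $T$ is alternating. It belongs to $\mathcal C$ and is fixed by $F$, whence $G'\subset Sp_N$. In general $\det\rho(V)$ is trivial, so the formula for the constant of the functional equation \cite{Lau} gives $\det\Theta(V,k)=1$. Theorem \ref{main}(2) for $\tau=\det$ then shows $G'\subset SL_N$. It remains to show that $G$ is the whole of $Sp_N$, respectively $SL_N$.

\subsection{Moments}

\begin{lem}\label{mom}
If $mh\le g-1$, then $\dim\End_G(T^{\otimes m})$ is at most $(2m-1)!!$ for self-dual $\rho$, and at most $m!$ otherwise.
\end{lem}

\begin{proof}
Put $\varphi=\bigl(Q^{-1/2}\sum_{x\in X_1(\FF_Q)}\tr\rho(g_x)\bigr)^m$. For good $V$ we have $|\varphi(V)|=|\tr\Theta(V,k)|^m$. By \eqref{end} and \eqref{sieve}, the dimension is at most $\limsup\langle\mathsf T_{|\varphi|^2}\Psi,\Psi\rangle$. On the other hand $\int|\varphi|^2$ tends to the stated number, which is a real or complex Gaussian moment. We show that the difference of these two quantities tends to $0$.

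Expand $|\varphi|^2$ as $Q^{-m}$ times a sum over $2m$-tuples of points. By Lemma \ref{poinc}(a), a tuple contributes to the difference only if $h\sum x_i$ is canonical. Then $\sum x_i$ is special and lies in one of finitely many divisor classes. By Clifford's theorem there are $O(Q^m)$ such tuples, and $O(Q^{m-1})$ of them meet $\Sigma$. By Lemma \ref{poinc}(b) and Corollary \ref{unif}(a), these last tuples contribute $O(Q^{-m})$ each, and the others $O(Q^{-m-1/4})$ each.
\end{proof}

Suppose $g\ge4h+1$. Lemma \ref{mom} with $m=4$ shows that $G$ has the same commutant on $T^{\otimes4}$ as $Sp_N$, respectively $GL_N$. For $N>6$, a reductive subgroup with this property contains the derived group, by Guralnick and Tiep \cite[Theorem 1.4]{GT}. This proves the first case.

\subsection{The adjoint representation}

Let $\rho=\ad$, $g\ge3$ and $p\nmid n$. Lemma \ref{mom} with $m=2$ and Larsen's alternative \cite{Ka04} show that $G$ is $Sp_N$ or finite. Suppose it is finite. It is irreducible, so its normaliser in $Sp_N$ is finite. By Proposition \ref{group}(a), all eigenvalues of all $\Theta(V,k)$ are roots of unity. We exclude this by adapting an integrality argument of Katz \cite[Chapter 8]{Ka12}.

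Choose a connected cyclic \'etale cover $\pi:C\to X$ of degree $n$, with generator $\gamma$ and Jacobian $J$. Let $k$ run over the multiples of the degree of their field of definition. A character $\chi$ of $J(\FF_Q)$ defines a rank one local system on $C$.

If $\chi\circ\gamma^j\ne\chi$ for $0<j<n$, then $V=\pi_*\chi$ lies in $E_n(k)$, and $H^1(C,\chi/\chi\circ\gamma)$ is a summand of $H^1(X,\ad V)$. Hence $\sum_{y\in C(\FF_Q)}\chi(y-\gamma y)$ is divisible by $Q^{1/2}$ as an algebraic integer. This sum is the Fourier transform at $\chi$ of
\[
\nu(b)=|\{y\in C(\FF_Q):y-\gamma y=b\}|,\qquad b\in J(\FF_Q).
\]
The map $y\mapsto y-\gamma y$ is not constant, since $\gamma$ acts non-trivially on $J$. So for large $k$, the function $\nu$ is non-zero, bounded, and supported on $O(Q)$ points.

For $0<j<n$, the abelian variety $(1-\gamma^j)J$ has dimension at least $g-1\ge2$. Thus a non-zero function supported on $O(Q)$ points is not invariant under $(1-\gamma^j)J(\FF_Q)$. We can therefore take successive differences of $\nu$, along one element of each of these $n-1$ subgroups, and obtain a non-zero bounded function $\nu'$ with integer values.

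The Fourier transform of $\nu'$ vanishes at the excluded characters, and is divisible by $Q^{1/2}$ at the others. By Fourier inversion, $Q^{1/2}$ divides $|J(\FF_Q)|\,\nu'$. But $|J(\FF_Q)|=\prod(1-\alpha^k)$, where no $\alpha$ is a root of unity, so its $p$-adic valuation is $O(\log k)$. This is a contradiction for large $k$.\qed

\end{document}
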